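\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
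\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\rB}{\mathsf r}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Collisionless sources for the Kerr metric]{Existence and Asymptotic Expansions of Collisionless Sources for the Kerr Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{83C05; 83C20; 35Q83; 35A10}
\keywords{Einstein--Vlasov system; Kerr metric; interior solution; nonrelativistic limit; augmented linearization}

\begin{abstract}
We consider stationary solutions of the Einstein--Vlasov system whose metric outside the matter is exactly a Kerr metric. For every mass $M>0$, every rotation parameter $a\in\R$ and every sufficiently large radius, we construct such a solution on $\R^4$. Its distribution function is nonnegative, compactly supported, and of any prescribed finite smoothness. Thus every Kerr metric is the exterior field of a regular, bounded star cluster. The construction also applies to other vacuum exteriors, and the solutions have convergent expansions in $c^{-2}$.
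\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Schwarzschild metric describes both a black hole and the field outside an ordinary spherical star. In the paper announcing its rotating generalization, Kerr asked for a corresponding interior solution \cite{Kerr}. There is no Birkhoff theorem for rotating bodies. The exterior field of such a body has infinitely many multipole moments, while those of the Kerr field are all fixed by two numbers. Finding a source for the Kerr metric is therefore an overdetermined problem. We refer to \cite{Krasinski} for its early history.

We take the matter to be a collisionless gas, the standard model of a star cluster. In units $G=c=1$, the Einstein--Vlasov system for particles of unit mass is
\begin{equation}\label{eq:EV}
 \operatorname{Ric}_g-\tfrac12\operatorname{Scal}_g\,g=8\pi\mathbf T,
 \qquad
 \mathbf T^{\mu\nu}=\int_{\R^3}f\,v^\mu v^\nu\,\frac{\mathrm dv}{v^0},
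 \qquad
 \mathbf X_gf=0 .
\end{equation}
Here $f\ge0$ is a function on the future mass shell, $\mathbf X_g$ is the geodesic spray, and the components refer to an orthonormal frame, so that $v^0=(1+|v|^2)^{1/2}$. The model contains no adjustable constitutive law, and it satisfies the dominant and strong energy conditions. The Kerr metric is
\[
 g_{M,a}=-\mathrm dt^2+\frac{2M\rB}{\Sigma}(\mathrm dt-a\sin^2\theta\dd\varphi)^2
 +\Sigma\Bigl(\frac{\mathrm d\rB^2}{\rB^2-2M\rB+a^2}+\mathrm d\theta^2\Bigr)
 +(\rB^2+a^2)\sin^2\theta\dd\varphi^2,
\]
where $\Sigma=\rB^2+a^2\cos^2\theta$.

Let $(\rho,\varphi,z)$ be cylindrical coordinates on $\R^3$, and let $r^2=\rho^2+z^2$. We look for metrics
\begin{equation}\label{eq:metric}
 g=-h^{-1}(\mathrm dt+A\dd\varphi)^2
 +h\bigl(\rho^2\mathrm d\varphi^2+\ee^{2k}\mathrm d\rho^2+\ee^{2k+2b}\mathrm dz^2\bigr),
 \qquad h=\ee^{-2U},
\end{equation}
whose coefficients depend on $\rho^2$ and $z^2$. For a body of mass $M$ and approximate radius $R$, we take $R$ as the unit of length and put
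\begin{equation}\label{eq:param}
 \varepsilon:=\frac MR,\qquad \alpha:=\frac{a}{\sqrt{MR}},\qquad \nu:=(\varepsilon,\alpha).
\end{equation}
If one sets $G=M=R=1$ and restores the speed of light, then $\varepsilon=c^{-2}$ and $\alpha$ is the angular momentum. We rescale the unknowns by
\begin{equation}\label{eq:scale}
\begin{gathered}
 X:=\rho^2,\qquad Y:=r^2,\qquad S:=hX,\\
 h=1+2\varepsilon(1+\Psi),\qquad k=\varepsilon^2X\kappa,\qquad
 b=\varepsilon^2\beta,\qquad A=\varepsilon^{3/2}XW,
\end{gathered}
\end{equation}
and regard
\[
 V:=(Y,\kappa,\beta,W)
\]
as a function of $(\Psi,S)$. The quantities $E=-g(v,\partial_t)$ and $L=g(v,\partial_\varphi)$ are constant along geodesics. Hence, for an integer $m\ge4$, the Vlasov equation is solved by
\begin{equation}\label{eq:f}
\begin{gathered}
 f=\varepsilon^{-1/2}E^{-6}\,\Phi(\eta,\lambda),\qquad
 \Phi(\eta,\lambda)=\eta_+^{\,m-5/2}\,\widehat\Phi(\eta,\lambda),\\
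 E^{-2}=:1+2\varepsilon(1+\eta),\qquad L/E=:\varepsilon^{1/2}\lambda,
\end{gathered}
\end{equation}
where $\widehat\Phi$ is analytic. At $\varepsilon=0$ the problem becomes the stationary Vlasov--Poisson system, with Newtonian potential $-(1+\Psi)$. Lynden-Bell observed that a Newtonian cluster can rotate and still have a spherical density \cite{LB60}. Its exterior potential is then $-1/r$, which is the limit of the Kerr field.

The sources previously proposed for the Kerr metric are of two kinds. The first kind is singular. It includes thin shells \cite{CruzIsrael}, Israel's disc of negative density \cite{Israel}, and infinitely thin discs of infinite extent \cite{BicakLedvinka,PichonLB}. The counter-rotating discs of Bi\v c\'ak and Ledvinka \cite{BicakLedvinka} are the closest collisionless predecessors of our result. For the second kind one chooses an interior metric and interprets its Einstein tensor as an anisotropic fluid \cite{GursesGursey,HPH}. The stresses are then not derived from equations of motion for the matter. For rigidly rotating polytropes, approximate computations indicate that a Kerr exterior is impossible \cite{MMR}.

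In the mathematical literature, gluing methods produce initial data with exact Kerr ends \cite{CorvinoSchoen,ChruscielDelay}, but do not make the resulting spacetimes stationary. Stationary rotating bodies were constructed by Heilig for fluids \cite{Heilig}, by Andersson, Beig and Schmidt for elastic matter \cite{ABS}, and by Andr\'easson, Kunze and Rein for \eqref{eq:EV} \cite{AKR}; see also the review \cite{AmesAndreasson}. In these works the matter ansatz is given and the exterior cannot be prescribed. We know of no earlier regular stationary solution with bounded matter support and an exact Kerr exterior, $a\ne0$, for a fixed matter model.

Our approach comes from the work of Chen, Guo and Zeng on the Dirac--Coulomb system \cite{CGZ}. They rescale the unknowns so that $c^{-2}$ becomes a regular parameter. They then add unknowns and linear side conditions until the limiting linearization is invertible, and apply the holomorphic implicit function theorem. Their augmentation has dimension six. Ours is infinite-dimensional, and the added unknowns determine the distribution function.

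Three further observations make this possible. First, the stresses generated by \eqref{eq:f} are the Cauchy data, on a surface determined by the metric, of a solution of the flat wave equation in three variables. This is a relativistic form of the inversion method of Fricke and Lynden-Bell \cite{Fricke,LB62}. Second, in the gauge \eqref{eq:metric} the only obstruction lies at the surface of the body. We remove it locally, using side conditions on Taylor coefficients which force the local solution to extend to the centre. Third, the Cauchy surface is itself unknown, and moving it would normally shrink the domain of analyticity. We avoid this loss by superposing plane waves adapted to its tangent planes.

The first theorem provides a source for every Kerr metric.

\begin{theorem}\label{thm:1.1}
For every integer $m\ge4$ there is $\delta>0$ with the following property. Let $M>0$, $a\in\R$ and $R>0$ satisfy
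\begin{equation}\label{eq:range}
 M\le\delta R,\qquad a^2\le\delta MR .
\end{equation}
Then \eqref{eq:EV} has a stationary, axisymmetric solution on $\R\times\R^3$, with $g\in C^m$ and $0\le f\in C^{m-3}$, such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item At each time, $f$ has compact support in position and momentum. The set $\Omega\subset\R^3$ where the energy density is positive is diffeomorphic to a ball and has analytic boundary.
\item The vacuum region $\R\times(\R^3\setminus\Omega)$ is isometric to the region
\begin{equation}\label{eq:region}
 \bigl\{\rB>R/2,\quad \rB^2+a^2\cos^2\theta\ge(R+2M)\,\rB\bigr\}
\end{equation}
of the Kerr metric $g_{M,a}$.
\item The spacetime is causally geodesically complete.
\end{enumerate}
\end{theorem}

\begin{remark*}
For given $M$ and $a$, condition \eqref{eq:range} holds for all large $R$. So the cases $|a|<M$, $|a|=M$ and $|a|>M$ are all covered. There is no surface layer, since $g$ is $C^m$ across $\partial\Omega$. The theorem does not treat radii comparable to $M$ or perfect fluid sources, and it asserts neither uniqueness nor stability.
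\end{remark*}

The special algebraic structure of the Kerr metric plays no part in the proof. Put
\[
 x:=1/r,\qquad y:=\rho^2/r^4 .
\]

\begin{theorem}\label{thm:1.2}
Let $g^{\ext}$ be a vacuum metric of the form \eqref{eq:metric}, defined for large $r$, with
\[
 U=x\,\cU_0(x,y),\qquad A=\rho^2x^3\cA_0(x,y),\qquad k=y\,\cK_0(x,y),\qquad b=0 .
\]
Assume that $\cU_0,\cA_0,\cK_0$ are real analytic near $(0,0)$ and that $M:=-\cU_0(0,0)>0$. Then, for every $m\ge4$ and all sufficiently large $R$, the conclusions of Theorem~\ref{thm:1.1} hold with \eqref{eq:region} replaced by the region $\{r>R/2,\ h\le1+2M/R\}$ of $g^{\ext}$.
\end{theorem}

The last theorem states that the post-Newtonian expansion of the Kerr sources converges.

\begin{theorem}\label{thm:1.3}
The solutions in Theorem~\ref{thm:1.1} have the form \eqref{eq:metric}--\eqref{eq:f}. With $\varepsilon=c^{-2}$,
\begin{equation}\label{eq:series}
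 V=\sum_{n=0}^\infty\frac{V_n(\alpha;\Psi,S)}{c^{2n}},\qquad
 \widehat\Phi=\sum_{n=0}^\infty\frac{\widehat\Phi_n(\alpha;\eta,\lambda)}{c^{2n}} .
\end{equation}
The coefficients are analytic in $\alpha$. Both series converge uniformly in the range \eqref{eq:range}, on fixed complex neighbourhoods of the values taken by $(\Psi,S)$ and $(\eta,\lambda)$ on the support of $f$. The term $V_0$ does not depend on $S$, and
\[
 \widehat\Phi_0=\phi_0(\eta)+\alpha\lambda\,\phi_1(\eta)
\]
defines a steady state of the Vlasov--Poisson system with spherical density, mass $1$, radius $1$ and angular momentum $\alpha$.
\end{theorem}

In Section~\ref{sec:2} we reduce the equations and solve the augmented problem near the surface of the body. Theorems~\ref{thm:1.1} and~\ref{thm:1.2} are proved in Section~\ref{sec:3}, and Theorem~\ref{thm:1.3} in Section~\ref{sec:4}.

\subsection*{Notations}
The integer $m\ge4$ is fixed from now on.
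\begin{itemize}
\item $\BB$ is the unit ball of $\C^2$, $\mathrm d\omega$ is its normalized volume, and $\ip\xi\omega=\xi_1\bar\omega_1+\xi_2\bar\omega_2$;
\item $\partial_l=\partial/\partial\xi_l$, and the subscripts $\rho,z,\Psi,S,B$ denote partial derivatives;
\item a holomorphic function $F$ is called real if $\overline{F(\bar\xi)}=F(\xi)$;
\item $F\lesssim F'$ means $F\le CF'$ for a constant $C$ independent of the varying quantities.
\end{itemize}

\section{Preliminary results}\label{sec:2}

Besides the holomorphic implicit function theorem in Banach spaces \cite[\S15]{Deimling}, we use two classical facts. The second concerns the wave equation
\begin{equation}\label{eq:wave0}
 \partial_1\partial_2P=\partial_3^2P .
\end{equation}

\begin{proposition}[{\cite[Theorems 1.12 and 2.10]{Zhu}, \cite[\S9.4]{Hormander}}]\label{prop:facts}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
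\item \emph{(Forelli--Rudin estimates)} Let $i\ge0$ and $l$ be integers. The operator
\[
 F\longmapsto\int_\BB\frac{(1-|\omega|^2)^{i}}{|1-\ip\xi\omega|^{3+l}}\,F(\omega)\dd\omega
\]
is bounded on $L^2(\BB)$ if $i-l\ge0$, and from $L^2(\BB)$ to $L^\infty(\BB)$ if $i-l\ge2$.
\item \emph{(Linear Cauchy--Kovalevskaya theorem)} There is $\theta_0>0$ such that the following holds. Let $\gamma,u_0,u_1$ be bounded and holomorphic on $\{|\xi_1|,|\xi_2|<2\}$, with $|\gamma|\le\theta_0$. Then \eqref{eq:wave0} has a unique holomorphic solution on $\{|\xi_1|,|\xi_2|<1,\ |\xi_3-\gamma|<2\theta_0\}$ with $(P,\partial_3P)=(u_0,u_1)$ on $\xi_3=\gamma$. It depends holomorphically on parameters if $\gamma,u_0,u_1$ do.
\end{enumerate}
\end{proposition}

The $L^\infty$ bound in (1) follows from \cite[Theorem 1.12]{Zhu} and the Cauchy--Schwarz inequality. In (2), the substitution $\xi_3\mapsto\xi_3-\gamma$ gives a linear noncharacteristic problem with uniformly bounded coefficients. The domain of existence is therefore independent of the data.

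We first compute the stresses. For $\Phi$ as in \eqref{eq:f}, define
\begin{equation}\label{eq:PPhi}
 P^\Phi(\Psi,S,B):=\int_{\R^3}\Phi\bigl(\Psi-\tfrac12|w|^2,\ \sqrt S\,w_3-B\bigr)\,w_1^2\dd w .
\end{equation}
We use an orthonormal coframe with $\vartheta^0=h^{-1/2}(\mathrm dt+A\dd\varphi)$ and $\vartheta^3=S^{1/2}\mathrm d\varphi$.

\begin{lemma}\label{lem:moments}
The function $P=P^\Phi$ satisfies
\begin{equation}\label{eq:wave}
 2P_{\Psi S}=P_{BB}.
\end{equation}
For $f$ as in \eqref{eq:f}, the nonzero components of $\mathbf T$ are
\begin{equation}\label{eq:moments}
\begin{aligned}
 \mu&:=\mathbf T^{00}=\varepsilon h^{3/2}P_\Psi,&
 j&:=\mathbf T^{03}=-\varepsilon^{3/2}h\sqrt S\,P_B,\\
 p&:=\mathbf T^{11}=\mathbf T^{22}=\varepsilon^2h^{1/2}P,\qquad&
 p_3&:=\mathbf T^{33}=\varepsilon^2h^{1/2}(P+2SP_S),
\end{aligned}
\end{equation}
where the right-hand sides are evaluated at $B=\varepsilon XW$.
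\end{lemma}

\begin{proof}
We have $v^0=h^{1/2}E$ and $v^3=(L+AE)/\sqrt S$. Set $w:=\varepsilon^{-1/2}E^{-1}v$. Since $|v|^2=hE^2-1=2\varepsilon E^2(\Psi-\eta)$, we get
\begin{equation}\label{eq:w}
 \eta=\Psi-\tfrac12|w|^2,\qquad \lambda=\sqrt S\,w_3-\varepsilon XW .
\end{equation}
The velocity is $v/v^0=(\varepsilon/h)^{1/2}w$, and $\mathrm dv=(v^0)^5(\varepsilon/h)^{3/2}\mathrm dw$. Hence
\[
 \mathbf T^{\mu\nu}=\varepsilon h^{3/2}\int\Phi\,\frac{v^\mu}{v^0}\frac{v^\nu}{v^0}\dd w .
\]
The components not listed in \eqref{eq:moments} vanish by parity. Let $\Phi_1:=\int_0^\eta\Phi\dd\eta$. As functions of $w$,
\[
 \partial_{w_1}\Phi_1=-w_1\Phi,\qquad
 \partial_{w_3}\Phi_1=-w_3\Phi+\sqrt S\,\partial_\lambda\Phi_1 .
\]
Integration by parts gives $P=\int\Phi_1$, and then
\[
 \int\Phi=P_\Psi,\qquad \int w_3\Phi=-\sqrt S\,P_B,\qquad \int w_3^2\Phi=P+2SP_S .
\]
This proves \eqref{eq:moments}. In the same way, $2P_{\Psi S}=S^{-1/2}\int w_3\,\partial_\lambda\Phi=\int\partial_\lambda^2\Phi_1=P_{BB}$.
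\end{proof}

Next we write the Einstein equations in the variables $(\Psi,S)$. Given $V$, define $h,k,b$ by \eqref{eq:scale} with $X:=S/h$, and put
\[
\begin{gathered}
 Z:=Y-X,\qquad \widehat U:=-\frac{\log h}{2\varepsilon},\\
 D:=\frac{\partial_\Psi+2\varepsilon X\partial_S}{Y_\Psi+2\varepsilon XY_S},\qquad
 T:=h(\partial_S-Y_SD),\qquad N:=D+T,\qquad \widetilde W:=N(XW).
\end{gathered}
\]
Thus $T$ and $D$ are the coordinate vector fields of the chart $(X,Y)$. In particular $\partial_\rho=2\rho N$ and $\partial_z=2zD$. Set
\begin{equation}\label{eq:ops}
\begin{aligned}
 \cE_1&:=D\kappa-4(N\widehat U)(D\widehat U)+\varepsilon h^{-2}\widetilde W\,DW,\\
 \cE_2&:=N(\beta+2X\kappa)-4X(N\widehat U)^2+\varepsilon h^{-2}\widetilde W^2\\
 &\qquad+\ee^{-2b}Z\bigl(4(D\widehat U)^2-\varepsilon h^{-2}X(DW)^2\bigr)-2X\cE_1,\\
 \cP_0&:=\frac{\ee^{-2k}}{8\pi h^{3/2}}\,N\beta,\\
 \cP_1&:=\frac{\ee^{-2k-b}}{16\pi h^{3/2}}
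 \Bigl[4N\bigl(h^{-2}\ee^{b}\widetilde W\bigr)+(4ZD+2)\bigl(h^{-2}\ee^{-b}DW\bigr)\Bigr].
\end{aligned}
\end{equation}
These expressions are holomorphic in $\varepsilon$ near $0$.

\begin{lemma}\label{lem:reduce}
Let $\varepsilon>0$. Consider an open set on which $\rho z\ne0$, the metric \eqref{eq:metric} is smooth, and $\mathrm d\Psi\wedge\mathrm dS\ne0$. If $g$ is vacuum, then the four expressions \eqref{eq:ops} vanish. If
\begin{equation}\label{eq:reduced}
 \cE_1=\cE_2=0,\qquad (\cP_0,\cP_1)=(P^\Phi,P^\Phi_B)\big|_{B=\varepsilon XW},
\end{equation}
then $(g,f)$ solves \eqref{eq:EV}.
\end{lemma}

\begin{proof}
Let $\mathbb G$ be the $(t,\varphi)$ block of $g$, so that $\det\mathbb G=-\rho^2$. Let $\bar g$ be the $(\rho,z)$ block, with connection $\nabla$ and Gauss curvature $\bar K$. The Ricci tensor is block diagonal. Its $(t,\varphi)$ block, with one index raised, and its $(\rho,z)$ block are
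\begin{equation}\label{eq:ricci}
 -\frac1{2\rho}\operatorname{div}_{\bar g}\bigl(\rho\,\mathbb G^{-1}\nabla\mathbb G\bigr)
 \qquad\text{and}\qquad
 \bar K\bar g-\frac{\nabla^2\rho}{\rho}+\frac{\mathrm d\rho^2}{\rho^2}
 -\frac14\operatorname{tr}\bigl[(\mathbb G^{-1}\mathrm d\mathbb G)^2\bigr].
\end{equation}
With $Q:=2\,\mathrm dU^2-\mathrm dA^2/(2h^2\rho^2)$, one finds
\[
 \tfrac14\operatorname{tr}\bigl[(\mathbb G^{-1}\mathrm d\mathbb G)^2\bigr]
 =Q+\rho^{-2}\mathrm d\rho^2-2\rho^{-1}\mathrm d\rho\dd U .
\]
In the trace-free part of the second block, the last term cancels against the contribution of the conformal factor $h$ to $\nabla^2\rho$. So that block is pure trace if and only if
\[
 k_z=\rho\,Q(\partial_\rho,\partial_z),\qquad
 (2k+b)_\rho=\rho\bigl(Q(\partial_\rho,\partial_\rho)-\ee^{-2b}Q(\partial_z,\partial_z)\bigr).
\]
By \eqref{eq:scale}, these equations read $\cE_1=0$ and $\cE_2+2X\cE_1=0$.

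Assume that they hold. Then the Einstein tensor divided by $8\pi$ has the same algebraic form as $\mathbf T$. Call its components $\tilde\mu,\tilde j,\tilde p,\tilde p_3$. We have $\operatorname{tr}(\mathbb G^{-1}\mathrm d\mathbb G)=2\,\mathrm d\rho/\rho$ and $(\mathbb G^{-1}\mathrm d\mathbb G)^\varphi{}_t=-\mathrm dA/(h\rho)^2$. The trace and the $({}^\varphi{}_t)$ entry of the first block in \eqref{eq:ricci} therefore give
\[
 b_\rho=16\pi\rho h\ee^{2k}\tilde p,\qquad
 \partial_\rho\Bigl(\frac{\ee^bA_\rho}{h^2\rho}\Bigr)
 +\partial_z\Bigl(\frac{\ee^{-b}A_z}{h^2\rho}\Bigr)=-16\pi\ee^{2k+b}\,\tilde j .
\]
Equivalently, $\tilde p=\varepsilon^2h^{1/2}\cP_0$ and $\tilde j=-\varepsilon^{3/2}h\sqrt S\,\cP_1$. This proves the assertion about vacuum metrics. It also shows that \eqref{eq:reduced} implies $\tilde p=p$ and $\tilde j=j$.

A stationary axisymmetric tensor of this form is divergence free exactly when
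\[
 \mathrm dp=(\mu+p)\frac{\mathrm dh}{2h}+(p_3-p)\frac{\mathrm dS}{2S}-\frac{j\dd A}{\sqrt{hS}} .
\]
The quantities \eqref{eq:moments} satisfy this identity by the chain rule. The quantities with tildes satisfy it by the Bianchi identity. Subtracting, we obtain
\[
 (\tilde\mu-\mu)\frac{\mathrm dh}{h}+(\tilde p_3-p_3)\frac{\mathrm dS}{S}=0 .
\]
Since $\mathrm dh$ and $\mathrm dS$ are independent, $\tilde\mu=\mu$ and $\tilde p_3=p_3$.
\end{proof}

At $\varepsilon=0$ we have $X=S$, $\widehat U=-1-\Psi$ and $D=q\partial_\Psi$, where $q:=1/Y_\Psi$. Then \eqref{eq:ops} becomes
\begin{equation}\label{eq:ops0}
\begin{aligned}
 \cE_1&=q\kappa_\Psi-4q^2(1-Y_S),\\
 \cE_2&=N\beta+2\kappa+2S\,T\kappa+4Yq^2-4Sq^2Y_S^2,\\
 8\pi\cP_0&=N\beta,\\
 16\pi\cP_1&=\bigl(4YD^2+10D+8S\,TD+4S\,T^2+8T\bigr)W .
\end{aligned}
\end{equation}
The next lemma supplies the limiting solution.

\begin{lemma}\label{lem:newton}
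There are $\Psi_0>0$ and real holomorphic functions $P_*$ and $V_*=(Y_*,\kappa_*,\beta_*,0)$ of $\Psi$, defined near $[0,\Psi_0]$, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $P_*$ is divisible by $\Psi^m$, and $\Psi^{3-m}P_*'''>0$ on $[0,\Psi_0]$.
\item $Y_*'<0$ on $[0,\Psi_0]$ and $Y_*(\Psi_0)=0$. Moreover,
\[
 V_*(0)=(1,-\tfrac12,0,0),\qquad V_*'(0)=(-2,-2,0,0).
\]
\item For $\varepsilon=0$ and $V=V_*$, we have $(\cE_1,\cE_2,\cP_0,\cP_1)=(0,0,P_*,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s>0$, define $P_*$ by $P_*'''=(\Psi/(\Psi+s))^{m-3}$ and $P_*(0)=P_*'(0)=P_*''(0)=0$. Let $\Psi_*(r)$ be the radial solution of
\begin{equation}\label{eq:poisson}
 -\Delta\Psi_*=4\pi P_*'(\Psi_*)
\end{equation}
with central value $1$, continued as long as it is positive. As $s\to0$, $P_*'$ tends to $\Psi^2/2$ in $C^1([0,1])$. The Lane--Emden solution of index $2$ has a simple first zero. Hence so does $\Psi_*$ for small $s$, and we fix such an $s$.

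For $c_1,c_2>0$, the function $c_1\Psi_*(c_2r)$ solves \eqref{eq:poisson} with $P_*$ replaced by $c_1^2c_2^2P_*(\cdot/c_1)$. We may therefore arrange that the first zero is $r=1$ and that $\Psi_*'(1)=-1$. Put $\Psi_0:=\Psi_*(0)$. Then (1) holds.

Equation \eqref{eq:poisson} is analytic, and $P_*'>0$ on $(0,\Psi_0]$. So $\Psi_*$ is an analytic function of $r^2$ near $[0,1]$, with negative derivative. Let $Y_*$ be its inverse, and set
\[
 q_*:=1/Y_*',\qquad \kappa_*:=-\frac12+4\int_0^\Psi q_*,\qquad \beta_*:=8\pi\int_0^\Psi\frac{P_*}{q_*}.
\]
This gives (2), and also (3) except for $\cE_2=8\pi P_*+2\kappa_*+4Y_*q_*^2$. That function vanishes at $\Psi=0$. Its derivative is
\[
 8\pi P_*'+2(6q_*+4Y_*q_*q_*')=8\pi P_*'+2\Delta\Psi_*=0 .\qedhere
\]
\end{proof}

Put $\cO_l:=\{\Psi\in\C:\operatorname{dist}(\Psi,[0,\Psi_0])<lr_0\}$. We fix $r_0\in(0,\frac14)$ so small that $P_*$, $V_*$ and $q_*$ are holomorphic near $\overline{\cO_4}$, and that the inequality in (1) holds on $\overline{\cO_1}\cap\R$.

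An \emph{exterior family} is a triple of real holomorphic functions $\cU,\cA,\cK$ of $(\nu,x,y)$, defined near $\{0\}\times\C^2$ and equal to $-1,0,-\frac12$ at $\nu=0$. For small real $\nu$ with $\varepsilon>0$, it defines a metric $g_\nu^{\ext}$ of the form \eqref{eq:metric} on $\{r>\frac12\}$ by
\begin{equation}\label{eq:family}
 U=\varepsilon x\,\cU,\qquad A=\varepsilon^{3/2}\rho^2x^3\cA,\qquad k=\varepsilon^2y\,\cK,\qquad b=0 .
\end{equation}
With $y=Sx^4/h$, the relation $1+\Psi=(\ee^{-2U}-1)/(2\varepsilon)$ reduces at $\nu=0$ to $1+\Psi=x$. It can therefore be solved for $x$ when $(\Psi,S)$ lies in a given bounded subset of $\overline{\cO_4}\times\C$ and $\nu$ is small. The exterior metric is then represented by
\begin{equation}\label{eq:Vext}
 V^{\ext}(\nu;\Psi,S):=(x^{-2},\,x^4\cK,\,0,\,x^3\cA),
\end{equation}
which is holomorphic in all its variables. By Lemma~\ref{lem:newton}(2), $V^{\ext}(0;\cdot)$ and $V_*$ have the same values and first derivatives on $\Psi=0$.

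\begin{lemma}\label{lem:kerr}
The Kerr metrics with $M=\varepsilon$ and $a=\varepsilon^{1/2}\alpha$ are given by an exterior family. For $\varepsilon=0$ and all small $\alpha$, this family satisfies $(\cU,\cA,\cK)=(-1,2\alpha,-\frac12)$.
\end{lemma}

\begin{proof}
Let $d:=M^2-a^2=\varepsilon^2-\varepsilon\alpha^2$. In the Weyl coordinates
\[
 \rho^2=\bigl((\rB-M)^2-d\bigr)\sin^2\theta,\qquad z=(\rB-M)\cos\theta,
\]
the Kerr metric has the form \eqref{eq:metric} with $b=0$ and
\[
 \ee^{2U}=1-\frac{2M\rB}\Sigma,\qquad
 A=\frac{2Ma\rB\sin^2\theta}{\Sigma-2M\rB},\qquad
 \ee^{2k}=1-\frac{M^2\sin^2\theta}{(\rB-M)^2-d\cos^2\theta}.
\]
Put $s:=x^2\sin^2\theta$. From $r^2=(\rB-M)^2-d\sin^2\theta$ we get $y=s(1+ds-dx^2)$. Hence
\[
\begin{gathered}
 \frac sy=\frac{2}{1-dx^2+\sqrt{(1-dx^2)^2+4dy}},\\
 \hat\rB:=x\rB=\sqrt{1+ds}+\varepsilon x,\qquad
 \widehat\Sigma:=x^2\Sigma=\hat\rB^2+\varepsilon\alpha^2(x^2-s).
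\end{gathered}
\]
These three functions are holomorphic near $\{0\}\times\C^2$ and equal $1$ at $\varepsilon=0$. The claim now follows from
\[
 \ee^{2U}=1-\frac{2\varepsilon x\hat\rB}{\widehat\Sigma},\qquad
 \cA=\frac{2\alpha\hat\rB\,s/y}{\widehat\Sigma-2\varepsilon x\hat\rB},\qquad
 \ee^{2k}=1-\frac{\varepsilon^2s}{1+2ds-dx^2}.\qedhere
\]
\end{proof}

We now introduce the function spaces. Consider the bounded convex domain
\[
 \cD:=\{\xi\in\BB:|\xi_1|+40|\xi_2|<2\}.
\]
For an integer $\sigma\ge0$, let $\cH^\sigma$ be the space of holomorphic functions on $\cD$ whose derivatives of order at most $\sigma$ belong to $L^2(\cD)$. By Sobolev embedding in real dimension four, $\cH^\sigma$ is an algebra for $\sigma\ge3$, and $\cH^5\subset C^2(\overline\cD)$. The monomials $\xi_1^i\xi_2^n$ form an orthogonal basis. Given an integer $K$, we write
\[
 \cH^\sigma=\cH^\sigma_-\oplus\cH^\sigma_+,
\]
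where $\cH_-^\sigma$ is spanned by the monomials with $i<K(n+2)$, and $\cH^\sigma_+$ by the others.

\begin{lemma}\label{lem:spaces}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Integration in $\xi_1$ from $0$ is a bounded map $\partial_1^{-1}:\cH^\sigma\to\cH^{\sigma+1}$.
\item If $K$ is large, then every $u\in\cH^\sigma_+$ with $\sigma\le4$ extends holomorphically to $\BB$, and $\|u\|_{H^\sigma(\BB)}\lesssim\|u\|_{\cH^\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(s):=\min\{\sqrt{1-s^2},(2-s)/40\}$. There is $s_1\in(\frac12,1)$ such that $\chi(s)=\sqrt{1-s^2}$ precisely on $[s_1,1]$. We have
\begin{equation}\label{eq:mono}
 \|\xi_1^i\xi_2^n\|^2_{L^2(\cD)}=\frac{2\pi^2}{n+1}\int_0^1s^{2i+1}\chi^{2n+2}\dd s .
\end{equation}
Since $-\chi'\ge1/40$ and $\chi(1)=0$, two integrations by parts give
\[
 \int_0^1s^{2i+3}\chi^{2n}\dd s\le40^2\,\frac{(2i+3)(2i+2)}{(2n+1)(2n+2)}\int_0^1s^{2i+1}\chi^{2n+2}\dd s .
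\]
The operator $\partial_2\partial_1^{-1}$ sends $\xi_1^i\xi_2^n$ to $\frac n{i+1}\xi_1^{i+1}\xi_2^{n-1}$, so it is bounded on $\cH^0$. So is $\partial_1^{-1}$. As $\partial_1\partial_1^{-1}$ is the identity and $\partial_2$ commutes with $\partial_1^{-1}$, this proves (1).

On $\BB$, formula \eqref{eq:mono} holds with $\chi^2$ replaced by $1-s^2$. With respect to the weight $s^{2i+1}(1-s^2)^{n+1}$, the mean of $1-s^2$ is $(n+2)/(i+n+3)$. If $i\ge(K-2)(n+2)$ and $K$ is large, this mean is at most $(1-s_1^2)/2$. By Markov's inequality, at least half of the integral then comes from $[s_1,1]$. Hence
\[
 \|\xi_1^i\xi_2^n\|_{L^2(\BB)}^2\le2\|\xi_1^i\xi_2^n\|_{L^2(\cD)}^2 .
\]
The derivatives of $u$ of order at most four contain only such monomials. This proves (2).
\end{proof}

Fix $K\ge m$ as in Lemma~\ref{lem:spaces}. The following lemma is the main analytic step. It uses a plane wave decomposition in the manner of Fantappi\`e and Leray; see \cite{APS}. As in the work of Kerzman and Stein \cite{KS}, a second order error in the kernel is absorbed by the convexity of the ball.

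\begin{lemma}\label{lem:lift}
There is a holomorphic family of bounded linear operators
\[
 \cC_\gamma:\cH^4_+\times\cH^3_+\longrightarrow\cH^4\times\cH^3,
\]
defined for $\gamma$ near $0$ in $\cH^5$, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\cC_0$ is the inclusion.
\item For all $\gamma$ and $u$, there is a holomorphic solution $P$ of \eqref{eq:wave0} on the polydisc $\{|\xi_1|<\frac12,\ |\xi_2|<\frac1{16},\ |\xi_3|<\frac1{10}\}$ which is divisible by $\xi_1^m$ and satisfies
\[
 (P,\partial_3P)\big|_{\xi_3=\gamma(\xi)}=\cC_\gamma u\qquad\text{near }\xi=0 .
\]
\item The map $(\gamma,u)\mapsto\cC_\gamma u$ commutes with the conjugation $F\mapsto\overline{F(\bar\xi)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Throughout, $\xi=(\xi_1,\xi_2)$. If $F$ is a homogeneous holomorphic polynomial of degree $n$, then the Bergman projection of $(1-|\omega|^2)^\sigma F$ is $\binom{n+\sigma+2}{\sigma}^{-1}F$. The multiplier $\binom{n+\sigma+2}{\sigma}$ is a polynomial of degree $\sigma$ in the Euler operator. Lemma~\ref{lem:spaces}(2) thus shows that $u=(u_0,u_1)$ has the representation
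\begin{equation}\label{eq:bergman}
 u_l(\xi)=\int_\BB\frac{G_l(\omega)\dd\omega}{(1-\ip\xi\omega)^3},\qquad
 G_l=(1-|\omega|^2)^{4-l}F_l,\qquad \|F_l\|_{L^2(\BB)}\lesssim\|u_l\|_{\cH^{4-l}},
\end{equation}
for $l=0,1$, with $F_l$ linear in $u_l$.

For $\omega\in\BB$, let $\omega^*$ be the nearest point of $\overline\cD$. Let $\gamma_\omega(\xi)$ be the first order Taylor polynomial of $\gamma$ at $\omega^*$. For $|\tau|\le2$, put
\[
 \zeta:=\ip\xi\omega+\tau\bigl(\xi_3-\gamma_\omega(\xi)\bigr),\qquad
 Q_\omega(\tau):=\tau^2-\bigl(\bar\omega_1-\tau\partial_1\gamma(\omega^*)\bigr)\bigl(\bar\omega_2-\tau\partial_2\gamma(\omega^*)\bigr).
\]
If $\gamma$ is small, then $|Q_\omega|\ge3$ on $|\tau|=2$. Define
\begin{equation}\label{eq:Ptilde}
 \widetilde P(\xi,\xi_3):=\frac1{2\pi\ii}\int_\BB\oint_{|\tau|=2}
 \Bigl[\frac{\tau\,G_0(\omega)}{(1-\zeta)^3}+\frac{G_1(\omega)}{2(1-\zeta)^2}\Bigr]
 \frac{\mathrm d\tau}{Q_\omega(\tau)}\dd\omega .
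\end{equation}

\emph{Step 1: the wave equation.}
On the polydisc $|\xi_1|,|\xi_2|\le\frac12$, $|\xi_3|\le\frac1{10}$, we have $|\zeta|\le\frac{19}{20}$ for small $\gamma$. So $\widetilde P$ is holomorphic there, and $|\widetilde P|\lesssim\|u\|$. The function $\zeta$ is affine in $(\xi,\xi_3)$, and
\[
 (\partial_3^2-\partial_1\partial_2)F(\zeta)=Q_\omega(\tau)F''(\zeta).
\]
After this operator is applied, the integrand in \eqref{eq:Ptilde} is holomorphic in $|\tau|\le2$. Thus $\widetilde P$ solves \eqref{eq:wave0}.

\emph{Step 2: the Cauchy data on the graph.}
Let $\xi\in\cD$ and $\xi_3=\gamma(\xi)$. Since $\cD$ is convex and contained in $\BB$,
\[
 |\xi-\omega^*|^2\le|\xi-\omega|^2\le2|1-\ip\xi\omega| .
\]
Taylor's formula gives $|\zeta-\ip\xi\omega|\lesssim\|\gamma\|_{\cH^5}|1-\ip\xi\omega|$. For small $\gamma$ we conclude that
\begin{equation}\label{eq:kernel}
 |1-\zeta|\ge\tfrac12|1-\ip\xi\omega| .
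\end{equation}
Hence \eqref{eq:Ptilde} and its $\xi_3$-derivative, evaluated at $\xi_3=\gamma(\xi)$, define holomorphic functions on all of $\cD$. We claim that their norms in $\cH^\sigma$ are $O(\|u\|)$, with $\sigma=4$ for the first and $\sigma=3$ for the second.

Differentiate at most $\sigma$ times under the integral. By the chain rule, each resulting term contains a product of $n$ derivatives of $\zeta$, of total order at most $\sigma$, and the power of $1-\zeta$ in it has been lowered by $n$. The derivatives of $\zeta$ of orders one and two are bounded. Those of orders three and four equal $\tau$ times the corresponding derivatives of $\gamma$, which lie in $L^2(\cD)$. By \eqref{eq:bergman} and \eqref{eq:kernel}, what remains is bounded by an operator of Proposition~\ref{prop:facts}(1) with $i-l=\sigma-n$, applied to $|F_0|$ or $|F_1|$.

If $n\ge\sigma-1$, then all the derivatives of $\zeta$ have order at most two, and the integral lies in $L^2$. If $n\le\sigma-2$, then at most one of them has order greater than two, and the integral lies in $L^\infty$. This proves the claim.

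\emph{Step 3: divisibility.}
Write $\widetilde P=\sum P_{in}(\xi_3)\xi_1^i\xi_2^n$, and let $P^\flat$ be the sum of the terms with $i<n+m$. The operator $\partial_3^2-\partial_1\partial_2$ preserves $i-n$, so $P^\flat$ solves \eqref{eq:wave0}. By Step 1, $|P_{in}|\lesssim2^{i+n}\|u\|$. Therefore
\[
 |P^\flat|\lesssim\|u\|\sum_{n\ge0}8^{-n}\sum_{i<n+m}4^i\lesssim\|u\|
 \qquad\text{for }|\xi_1|\le2,\ |\xi_2|\le\tfrac1{16},\ |\xi_3|\le\tfrac1{10}.
\]
On $\cD$ we have $|\xi_1|<1$ and $|\xi_2|<\frac1{20}$. Expanding in powers of $\xi_3$, we see that the Cauchy data of $P^\flat$ on $\xi_3=\gamma$ are $O(\|u\|)$ in the algebra $\cH^5$.

Set $P:=\widetilde P-P^\flat$, and let $\cC_\gamma u$ be its Cauchy data on the graph. This gives (2). The operators $\cC_\gamma$ are uniformly bounded. Each value $(\cC_\gamma u)(\xi)$ is holomorphic in $\gamma$, because $\omega^*$ does not depend on $\gamma$. Hence $\gamma\mapsto\cC_\gamma$ is holomorphic. The construction is invariant under conjugation, which gives (3).

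Finally, let $\gamma=0$. Then $(2\pi\ii)^{-1}\oint\tau^lQ_\omega^{-1}\mathrm d\tau$ equals $0,1,0$ for $l=0,1,2$. By \eqref{eq:bergman}, the Cauchy data of $\widetilde P$ on $\xi_3=0$ are $(u_0,u_1)$. Since $K\ge m$, these contain no monomial with $i<n+m$. So the Cauchy data of $P^\flat$ vanish, and (1) follows.
\end{proof}

We can now define the augmented problem. For $0<\ell_1<r_0$ and $\ell_2\ge1$, substitute
\begin{equation}\label{eq:xi}
 \Psi=\ell_1\xi_1,\qquad S=\ell_2\xi_2,\qquad B=\ell_3\xi_3,\qquad \ell_3:=\sqrt{\ell_1\ell_2/2}.
\end{equation}
This turns \eqref{eq:wave} into \eqref{eq:wave0}. Let $I:=\ell_1\partial_1^{-1}$ denote integration in $\Psi$ from $0$, and put
\[
 \cX:=(\cH^4_-\times\cH^4\times\cH^4\times\cH^3_-)\times(\cH^4_+\times\cH^3_+),\qquad
 \cY:=\cH^4\times\cH^4\times\cH^4\times\cH^3 .
\]
Fix an exterior family. For $(\mathbf v,u)\in\cX$, set
\begin{equation}\label{eq:ansatz}
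 V:=V_*+V^{\ext}(\nu;\cdot)-V^{\ext}(0;\cdot)+(I\mathbf v_1,I\mathbf v_2,I\mathbf v_3,I^2\mathbf v_4),
 \qquad \gamma:=\varepsilon XW/\ell_3 .
\end{equation}
By construction,
\begin{equation}\label{eq:bc}
 V=V^{\ext}(\nu;\cdot),\qquad W_\Psi=W^{\ext}_\Psi(\nu;\cdot)\qquad\text{on }\Psi=0 .
\end{equation}
With $J:=\operatorname{diag}(1,\ell_3)$, define
\begin{equation}\label{eq:F}
 \cF(\nu;\mathbf v,u):=\Bigl(\cE_1,\ \cE_2,\ (\cP_0-P_*,\cP_1)-J^{-1}\cC_\gamma Ju\Bigr).
\end{equation}
The added unknown is $u$. The side conditions are $\mathbf v_1\in\cH_-^4$ and $\mathbf v_4\in\cH^3_-$.

The components of $V$ lie in $\cH^5$. The expressions $\cE_1,\cE_2,\cP_0$ have order one, and $\cP_1$ has order two. By Lemma~\ref{lem:lift} and the algebra property, $\cF$ is a holomorphic map from a neighbourhood of $0$ in $\C^2\times\cX$ to $\cY$. This neighbourhood may depend on $\ell_1$ and $\ell_2$. Lemma~\ref{lem:newton} gives $\cF(0;0,0)=0$.

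\begin{lemma}\label{lem:iso}
There is $\ell_1\in(0,r_0)$ such that $\cL:=D_{(\mathbf v,u)}\cF(0;0,0)$ is an isomorphism from $\cX$ onto $\cY$ for every $\ell_2\ge1$.
\end{lemma}

\begin{proof}
At $\nu=0$ we have $\gamma=0$, so the last term in \eqref{eq:F} equals $u$. It remains to linearize \eqref{eq:ops0} at $V_*$.

By Lemma~\ref{lem:spaces}(1), the operators
\begin{equation}\label{eq:small}
 I,\qquad \partial_SI=\ell_1\ell_2^{-1}\partial_2\partial_1^{-1},\qquad S\partial_SI=\ell_1\xi_2\partial_2\partial_1^{-1}
\end{equation}
have norm $O(\ell_1)$ on $\cH^3$ and $\cH^4$, uniformly in $\ell_2\ge1$. Multiplication by a fixed holomorphic function $F(\Psi)$ differs from $F(0)$ by an operator of norm $O(\ell_1)$.

The function $V_*$ does not depend on $S$, and its last component vanishes. Hence the term $Sq^2Y_S^2$ does not contribute to $\cL$, and the linearization of $\cP_1$ involves only $\mathbf v_4$. The linearization of $S\,T\kappa$ is
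\[
 S\partial_SI\mathbf v_2-q_*\kappa_*'\,S\partial_SI\mathbf v_1 .
\]
Those of $S\,TDW$ and $S\,T^2W$ are $q_*S\partial_SI\mathbf v_4$ and $(S\partial_SI)(\partial_SI)\mathbf v_4$. So every term is a fixed function of $\Psi$ times a product, possibly empty, of the operators \eqref{eq:small}, applied to some $\mathbf v_l$.

The variation of $q$ is $-q_*^2\mathbf v_1$, and $q_*(0)=-\frac12$. Using Lemma~\ref{lem:newton}(2), we obtain $\cL=\cL_0+O(\ell_1)$ uniformly in $\ell_2$, where
\begin{equation}\label{eq:L0}
 \cL_0(\mathbf v,u)=\Bigl(-\frac{\mathbf v_1+\mathbf v_2}2,\ \ \mathbf v_1-\frac{\mathbf v_3}2,\ \
 -\frac{\mathbf v_3}{16\pi}-u_0,\ \ \frac{\mathbf v_4}{16\pi}-u_1\Bigr).
\end{equation}
Consider the equation $\cL_0(\mathbf v,u)=\mathbf y$. Its first two components give $\mathbf v_2$ and $\mathbf v_3$ in terms of $\mathbf v_1$. The last two then become
\[
 \frac{\mathbf v_1}{8\pi}+u_0=\frac{\mathbf y_2}{8\pi}-\mathbf y_3,\qquad
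 \frac{\mathbf v_4}{16\pi}-u_1=\mathbf y_4 .
\]
They have a unique solution, since $\cH^\sigma=\cH^\sigma_-\oplus\cH^\sigma_+$. Thus $\cL_0$ is an isomorphism, and it does not depend on $\ell_1$ or $\ell_2$. A Neumann series completes the proof.
\end{proof}

We fix this $\ell_1$. The number $\ell_2$ will be chosen in Section~\ref{sec:3}.

\begin{proposition}\label{prop:local}
For every $\ell_2\ge1$ and all small $\nu\in\C^2$, the equation $\cF(\nu;\mathbf v,u)=0$ has a unique small solution. This solution is holomorphic in $\nu$, vanishes at $\nu=0$, and is real for real $\nu$. Near $(\Psi,S)=(0,0)$, the corresponding $V$ satisfies
\begin{equation}\label{eq:local}
 \cE_1=\cE_2=0,\qquad (\cP_0,\cP_1)=(P,P_B)\big|_{B=\varepsilon XW},
\end{equation}
where $P$ is a holomorphic solution of \eqref{eq:wave} near the origin which is divisible by $\Psi^m$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:iso} and the holomorphic implicit function theorem. Reality follows from uniqueness and Lemma~\ref{lem:lift}(3). For $P$, take the sum of $P_*(\Psi)$ and the function which Lemma~\ref{lem:lift}(2) associates with $\gamma$ and $Ju$.
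\end{proof}

\section{Existence of sources with a prescribed exterior}\label{sec:3}

Proposition~\ref{prop:local} describes only a thin layer around the surface $\Psi=0$. We now extend it to the centre of the body and recover the distribution function. Put $\Lambda:=2+2\sqrt{\Psi_0+1}$, and fix $R_1\ge9$ such that
\begin{equation}\label{eq:R1}
 \theta_0\sqrt{r_0R_1/6}>\Lambda+1 .
\end{equation}

\begin{lemma}\label{lem:extV}
If $\ell_2$ is large enough, then for small $\nu$ the function $V$ extends to $\cO_3\times\{|S|<R_1\}$. The extension is holomorphic in $(\nu,\Psi,S)$, equals $V_*$ at $\nu=0$, and satisfies $\cE_1=\cE_2=0$.
\end{lemma}

\begin{proof}
The closed polydisc $\{|\xi_1|\le\frac12,\ |\xi_2|\le\frac1{40}\}$ lies in $\cD$. So the Taylor coefficients of a function $F\in\cH^0_-$ satisfy $|F_{in}|\lesssim2^i40^n\|F\|$. They vanish for $i\ge K(n+2)$. Let $\Lambda_1:=(\Psi_0+1)/\ell_1$. For $|\xi_1|\le\Lambda_1$,
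\[
 \sum_{i,n}|F_{in}\xi_1^i\xi_2^n|\lesssim\|F\|\sum_{n\ge0}(2\Lambda_1)^{K(n+2)}(40|\xi_2|)^n .
\]
Hence $\mathbf v_1$ and $\mathbf v_4$ extend holomorphically to
\[
 \cO_4\times\bigl\{|S|<\ell_2(2\Lambda_1)^{-K}/40\bigr\},
\]
with holomorphic dependence on $\nu$. Neither $\Lambda_1$ nor $K$ depends on $\ell_2$. We may therefore fix $\ell_2$ so that the last radius exceeds
\[
 R_2:=R_1+2\sup_{\cO_4}|Y_*|+2 .
\]
By \eqref{eq:ansatz}, the functions $Y$ and $W$ then extend to $\cO_4\times\{|S|<R_2\}$ for small $\nu$. At $\nu=0$ they equal $Y_*$ and $0$.

The other two components solve ordinary differential equations. The equation $\cE_1=0$ gives $D\kappa$ in terms of $Y$ and $W$. It determines $\kappa$ by integration along the curves $X=\mathrm{const}$, starting from the values \eqref{eq:bc}. The equation $\cE_2=0$ then gives $N\beta$ as a known affine function of $\ee^{-2\varepsilon^2\beta}$. This is an ordinary differential equation along the curves $Z=\mathrm{const}$, with $\beta=0$ on $\Psi=0$.

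At $\nu=0$ the two families of curves are $S=\mathrm{const}$ and $S-Y_*(\Psi)=\mathrm{const}$. They are graphs over the convex set $\cO_4$. The curves through points with $|S|\le R_1$ stay in $\{|S|\le R_2-2\}$, and the solutions $\kappa_*$ and $\beta_*$ exist along them. Holomorphic dependence on parameters now extends first $\kappa$ and then $\beta$, for small $\nu$. By uniqueness, the extensions agree with the local solution near $(0,0)$.
\end{proof}

From now on $\ell_2$ is fixed, and only $\nu$ is decreased.

\begin{lemma}\label{lem:Phi}
There is a real holomorphic function $\widehat\Phi(\nu;\eta,\lambda)$, defined for small $\nu$ on $\cO_1\times\{|\lambda|<\Lambda+1\}$, such that the following holds for small real $\nu$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\widehat\Phi>0$ on $[0,\Psi_0+r_0/2]\times[-\Lambda,\Lambda]$.
\item With $\Phi=\eta_+^{m-5/2}\widehat\Phi$, the equations \eqref{eq:reduced} hold for $0\le\Psi\le\Psi_0+r_0/2$ and $0\le S\le2$.
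\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:extV}, the functions $\cP_0$, $\cP_1$ and $\varepsilon XW$ are holomorphic on $\cO_3\times\{|S|<R_1\}$, and the last one tends to zero with $\nu$. For $\Psi_1\in[0,\Psi_0]$, apply Proposition~\ref{prop:facts}(2) in the variables
\[
 \Psi=\Psi_1+r_0\xi_1,\qquad S=\tfrac13R_1\xi_2,\qquad B=\sqrt{r_0R_1/6}\;\xi_3 .
\]
This solves \eqref{eq:wave} with $(P,P_B)=(\cP_0,\cP_1)$ on $B=\varepsilon XW$. By uniqueness, the solutions for different $\Psi_1$ agree where their domains overlap. In view of \eqref{eq:R1}, we obtain a solution $P$ on
\[
 \cO_1\times\{|S|<3\}\times\{|B|<\Lambda+1\}.
\]
It is real, holomorphic in $\nu$, and equal to $P_*$ at $\nu=0$. Near the origin it has the same Cauchy data as the function in Proposition~\ref{prop:local}, so the two coincide there. By the identity theorem, $P$ is divisible by $\Psi^m$ on its whole domain.

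Write $\partial_\Psi^3P(\eta,0,-\lambda)=\eta^{m-3}H(\eta,\lambda)$, and define
\begin{equation}\label{eq:abel}
 \widehat\Phi(\eta,\lambda):=\frac1{2^{3/2}\pi^2}\int_0^1\frac{s^{m-3}}{\sqrt{1-s}}\,H(s\eta,\lambda)\dd s .
\end{equation}
At $\nu=0$ we have $H=\eta^{3-m}P_*'''$, which is positive for real $\eta\in\cO_1$. So (1) holds for small real $\nu$.

Let $I^s$ denote the Riemann--Liouville integral of order $s$ in the first variable, with base point $0$. Polar coordinates in \eqref{eq:PPhi} give
\[
 P^\Phi(\cdot,0,B)=(2\pi)^{3/2}I^{5/2}\Phi(\cdot,-B).
\]
Formula \eqref{eq:abel} says that $\Phi(\cdot,-B)=(2\pi)^{-3/2}I^{1/2}\partial_\Psi^3P(\cdot,0,B)$. Hence $P^\Phi=P$ on $S=0$.

Now let $0\le\Psi\le\Psi_0+r_0/2$, $0\le S\le2$ and $|B|\le1$. On this box, \eqref{eq:PPhi} involves $\Phi$ only for $|\lambda|<\Lambda$. Substitute $w=\sqrt\Psi\,w'$, and note that the resulting integral is even in $\sqrt{S\Psi}$. It follows that $P^\Phi$ is $\Psi^m$ times a function which is analytic near the box.

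Expand $P^\Phi-P=\sum_nS^nF_n(\Psi,B)$ at the origin. Both functions solve \eqref{eq:wave} and vanish on $\Psi=0$. Therefore
\[
 F_0=0,\qquad 2(n+1)\partial_\Psi F_{n+1}=\partial_B^2F_n,\qquad F_{n+1}(0,B)=0 .
\]
Thus every $F_n$ vanishes, and $P^\Phi=P$ on the box by analytic continuation. Since $|\varepsilon XW|\le1$ for small $\nu$, this proves (2).
\end{proof}

\begin{lemma}\label{lem:match}
Let $\nu$ be small and real, with $\varepsilon>0$, and suppose that $g^{\ext}_\nu$ is vacuum. Then $V-V^{\ext}$ is divisible by $\Psi^{m+1}$.
\end{lemma}

\begin{proof}
By the identity theorem it suffices to work near $(\Psi,S)=(0,0)$. For $V^{\ext}$, the four expressions \eqref{eq:ops} vanish, by Lemma~\ref{lem:reduce} and analyticity. For $V$, they are divisible by $\Psi^m$, by \eqref{eq:local}.

On $\Psi=0$, both functions have the data \eqref{eq:bc} and solve $\cE_1=\cE_2=\cP_0=0$. Regard these as three algebraic equations for $(Y_\Psi,\kappa_\Psi,\beta_\Psi)$. Both solutions are close to $(-2,-2,0)$. At that point, and at $\nu=0$, the Jacobian is given by the first three components of \eqref{eq:L0} with $u=0$, and it is invertible. Hence $V_\Psi=V^{\ext}_\Psi$ on $\Psi=0$.

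The expressions $\partial_\Psi\cE_1$, $\partial_\Psi\cE_2$, $\partial_\Psi\cP_0$ and $\cP_1$ form a quasilinear system of second order. On $\Psi=0$, the coefficient matrix of $V_{\Psi\Psi}$ is close to the invertible matrix of $\mathbf v\mapsto\cL_0(\mathbf v,0)$. The functions $V$ and $V^{\ext}$ have the same Cauchy data, and their right-hand sides differ by $O(\Psi^{m-1})$. Differentiating the system $0,1,\dots,m-2$ times in $\Psi$, we find successively that $\partial_\Psi^lV=\partial_\Psi^lV^{\ext}$ on $\Psi=0$ for $l=2,\dots,m$.
\end{proof}

\begin{proposition}\label{prop:glue}
Under the assumptions of Lemma~\ref{lem:match}, the system \eqref{eq:EV} has a stationary, axisymmetric solution on $\R^4$ with $g\in C^m$ and $0\le f\in C^{m-3}$. It satisfies \textup{(1)} and \textup{(3)} of Theorem~\ref{thm:1.1}, and its vacuum region is the region $\{r>\frac12,\ h\le1+2\varepsilon\}$ of $g_\nu^{\ext}$.
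\end{proposition}

\begin{proof}
For $0\le X\le\frac32$, the function $\Psi\mapsto Y(\Psi,hX)$ is $C^1$-close to $Y_*$ on the interval $[-r_0/2,\Psi_0+r_0/2]$. So it has negative derivative, it is larger than $1$ at the left endpoint, and it is negative at the right endpoint. Consequently there is $r_1\in(1,\frac65)$, independent of $\nu$, such that the equation
\[
 \rho^2+z^2=Y(\Psi,h\rho^2)
\]
defines $\Psi$ as an analytic function of $(\rho^2,z^2)$ on $\{r<r_1\}$. This function tends to $\Psi_*$ in $C^1$ as $\nu\to0$. Thus $\Omega:=\{\Psi>0\}$ is a small analytic deformation of the unit ball, and $S\le2$ on it.

Define $g$ on $\{r<r_1\}$ by \eqref{eq:metric} and \eqref{eq:scale}. It is analytic in Cartesian coordinates, including on the axis, because $\rho^2\mathrm d\varphi$ and $\rho\dd\rho$ are analytic forms and
\[
 A\dd\varphi=\varepsilon^{3/2}W\rho^2\mathrm d\varphi,\qquad
 \rho^2\mathrm d\varphi^2+\ee^{2k}\mathrm d\rho^2
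 =(\rho^2\mathrm d\varphi^2+\mathrm d\rho^2)+\frac{\ee^{2\varepsilon^2X\kappa}-1}{X}(\rho\dd\rho)^2 .
\]

Let $\Psi^{\ext}$ be the function $\Psi$ of the metric $g_\nu^{\ext}$. It is uniformly close to $1/r-1$ on $\{r>\frac12\}$. Near $r=1$ it solves the same implicit equation, with $Y^{\ext}$ in place of $Y$. By Lemma~\ref{lem:match},
\[
 \R^3\setminus\Omega=\{r>\tfrac12,\ \Psi^{\ext}\le0\},
\]
and the functions $\Psi,\kappa,\beta,W$ of the two metrics agree on $\partial\Omega$ together with their derivatives up to order $m$. We keep $g$ in $\Omega$ and set $g:=g_\nu^{\ext}$ outside. The result is a $C^m$ metric on $\R^4$.

Define $f$ by \eqref{eq:f} and Lemma~\ref{lem:Phi} where $\eta>0$, and set $f=0$ elsewhere. By \eqref{eq:w}, the set $\{\eta\ge0\}$ is compact at each time and projects onto $\overline\Omega$. On this set $\eta\le\Psi_0+r_0/2$ and $|\lambda|<\Lambda$. Therefore $f$ is well defined, nonnegative and of class $C^{m-3}$, and the density is positive exactly on $\Omega$. As a function of $E$ and $L$, it solves the Vlasov equation.

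By Lemmas~\ref{lem:reduce} and~\ref{lem:Phi}, the Einstein equations hold on $\Omega\cap\{\rho z\ne0\}$. By continuity they hold on $\overline\Omega$. Outside $\Omega$, the metric is vacuum and $f=0$.

Finally, the Cartesian components of $g$ are uniformly close to those of the Minkowski metric. Along a causal geodesic, all components of the tangent vector are therefore bounded by a multiple of the conserved energy. On a bounded interval of affine parameter the geodesic stays in a compact subset of the tangent bundle, so it is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1.1}]
Take $R$ as the unit of length. The Kerr parameters become $\varepsilon$ and $\varepsilon^{1/2}\alpha$, and \eqref{eq:range} says that $\varepsilon\le\delta$ and $\alpha^2\le\delta$. Apply Proposition~\ref{prop:glue} to the family of Lemma~\ref{lem:kerr}. The inequality $h\le1+2\varepsilon$ is equivalent to $\Sigma\ge(1+2\varepsilon)\rB$. It fails near $r=\frac12$, and $\rB/r$ is close to $1$, so the condition $r>\frac12$ may be replaced by $\rB>\frac12$.

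The system \eqref{eq:EV} is invariant when lengths are multiplied by $R$ and $f$ by $R^{-2}$. This rescaling turns the vacuum region into \eqref{eq:region}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1.2}]
The leading terms of the equation $k_z=\rho\,Q(\partial_\rho,\partial_z)$ at infinity give $\cK_0(0,0)=-M^2/2$. Hence
\[
 (\cU,\cA,\cK)(\nu,x,y):=\Bigl(\frac{\cU_0}{M},\ \frac{\alpha\cA_0}{M^2},\ \frac{\cK_0}{M^2}\Bigr)
 \Bigl(\frac{\varepsilon x}M,\frac{\varepsilon^2y}{M^2}\Bigr)
\]
is an exterior family. For $\varepsilon=M/R$ and $\alpha=\varepsilon^{1/2}$, the metric $g_\nu^{\ext}$ is $g^{\ext}$ written with $R$ as the unit of length. In particular it is vacuum. Apply Proposition~\ref{prop:glue} and scale back.
\end{proof}

\section{Asymptotic expansions of the sources}\label{sec:4}

Throughout this section the exterior family is that of Lemma~\ref{lem:kerr}, and $\varepsilon=c^{-2}$.

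\begin{lemma}\label{lem:series}
After $\delta$ is decreased, the expansions \eqref{eq:series} hold in the sense stated in Theorem~\ref{thm:1.3}.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:extV} and~\ref{lem:Phi}, there is $\delta_1\in(0,1)$ such that $V$ and $\widehat\Phi$ are holomorphic and bounded for $|\varepsilon|,|\alpha|\le\delta_1$ on
\[
 \cO_{3/4}\times\{|S|<3\}\qquad\text{and}\qquad\cO_{3/4}\times\{|\lambda|<\Lambda+\tfrac12\},
\]
respectively. By the proof of Proposition~\ref{prop:glue}, these sets contain the values taken on the support of $f$. Let $V_n$ and $\widehat\Phi_n$ be the Taylor coefficients in $\varepsilon$. They are holomorphic in $\alpha$, and Cauchy's inequality gives
\[
 |V_n|+|\widehat\Phi_n|\lesssim\delta_1^{-n}.
\]
It suffices to take $\delta\le\delta_1^2/2$.
\end{proof}

\begin{lemma}\label{lem:leading}
There are analytic functions $W_*(\Psi)$, $\phi_0(\eta)$ and $\phi_1(\eta)$ such that
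\[
 V_0=(Y_*,\kappa_*,\beta_*,\alpha W_*),\qquad \widehat\Phi_0=\phi_0+\alpha\lambda\phi_1 .
\]
Set $\Psi_*:=1/r-1$ for $r>1$, and let $w_3$ be the azimuthal component of the velocity $w$. Then
\[
 f_0:=\eta_+^{m-5/2}\,\widehat\Phi_0(\eta,\lambda),\qquad \eta=\Psi_*(r)-\tfrac12|w|^2,\quad\lambda=\rho w_3,
\]
is a steady state of the Vlasov--Poisson system with potential $-(1+\Psi_*)$, mass $1$ and angular momentum $\alpha$.
\end{lemma}

\begin{proof}
Let $\varepsilon=0$. Then $\gamma=0$, and Lemma~\ref{lem:kerr} gives
\[
 V^{\ext}(\nu;\cdot)-V^{\ext}(0;\cdot)=\bigl(0,0,0,2\alpha(1+\Psi)^3\bigr).
\]
The first three expressions in \eqref{eq:ops0} do not contain $W$. So the first three components of $\cF$ vanish when $\mathbf v_1=\mathbf v_2=\mathbf v_3=u_0=0$.

The fourth component is then a linear equation for $(\mathbf v_4,u_1)$, whose right-hand side is $\alpha$ times a function of $\Psi$. Its operator is the last diagonal block of $\cL$. This block and the corresponding block of $\cL_0^{-1}$ preserve the functions which are independent of $S$. By the Neumann series, the solution is $\alpha$ times a pair of functions of $\Psi$. The uniqueness in Proposition~\ref{prop:local} now gives the stated form of $V_0$.

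It also shows that $\cP_0=P_*$ and $\cP_1=\alpha P_1(\Psi)$ for some function $P_1$. The solution of \eqref{eq:wave} with these data on $B=0$ is $P=P_*+\alpha BP_1$. Formula \eqref{eq:abel} gives the stated form of $\widehat\Phi_0$.

The function $f_0$ depends only on integrals of motion in the potential $-(1+\Psi_*)$. By the proof of Lemma~\ref{lem:moments}, its density in the unit ball is $P_*'(\Psi_*)$ and its azimuthal momentum density is $-\alpha\rho P_1(\Psi_*)$. Thus \eqref{eq:poisson} is the Poisson equation for $f_0$, and the mass is $-\Psi_*'(1)=1$.

Regard $W_*$ as a function of $r$. The last line of \eqref{eq:ops0} reads $r^{-4}(r^4W_*')'=16\pi P_1$, and \eqref{eq:bc} gives $W_*'(1)=-6$. Hence the angular momentum is
\[
 -\alpha\int_{\{r<1\}}\rho^2P_1=-\frac{8\pi\alpha}3\int_0^1r^4P_1\dd r=-\frac\alpha6\,W_*'(1)=\alpha .\qedhere
\]
\end{proof}

Theorem~\ref{thm:1.3} follows from Lemmas~\ref{lem:series} and~\ref{lem:leading}.

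\end{document}
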